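\documentclass[oneside,10pt]{amsart}
\usepackage[a4paper,width=160mm,top=27mm,bottom=27mm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\oW}{\overline{W}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pt}{\partial}
\newcommand{\ld}{\lambda}
\newcommand{\vare}{\varepsilon}
\DeclareMathOperator{\dv}{div}
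\DeclareMathOperator{\Av}{Av}
\numberwithin{equation}{section}

\begin{document}

\title[Blow-up without symmetry on $\R^d\times\T$]{Finite time blow-up without symmetry or finite variance for the intercritical nonlinear Schr\"odinger equation on $\R^d\times\T$ and $\R^{d+1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing intercritical nonlinear Schr\"odinger equation (NLS), with one or two powers, on the waveguide manifold $\R^d\times\T$. For every $d\geq1$ we prove that all $H^1$-solutions below the ground state with negative semivirial blow up in finite time. This removes the radial symmetry and the restriction $d\geq3$ from the blow-up theorem of Forcella, Luo and Zhao. The proof also covers the Euclidean NLS with critical index $\frac12<s_c<1$, and so completes the finite time blow-up theorem below the ground state in the intercritical range. We also obtain an upper bound on the blow-up rate of arbitrary $H^1$-solutions, whose exponent is optimal on $\R^3$ up to the endpoint. The main novelty is a solution-dependent virial multiplier which is a dilation in all directions but one wherever the mass concentrates on a set of dimension less than two.
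\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Background and motivation}
This paper concerns the formation of singularities for the nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
(i\pt_t+\Delta)u=\mu|u|^pu-|u|^qu
\end{equation}
on the waveguide manifold $\R^d_x\times\T_y$, where $\T=\R/2\pi\Z$, and on $\R^{d+1}$. We assume that
\begin{equation}\label{range}
d\geq1,\qquad \mu\in\{-1,0,1\},\qquad \frac4d<p<q<\frac4{d-1}.
\end{equation}
The critical index $s_c:=\frac{d+1}2-\frac2q$ of the total space then lies in $(\frac12,1)$.

On Euclidean spaces, negative energy forces finite time blow-up if the datum has finite variance \cite{Glassey} or, under restrictions on the exponent, if it is radial \cite{OT}. For general $H^1$-data one knew for a long time only that the solution either blows up or is unbounded in $H^1$ as $t\to\infty$, see \cite{HR,DWZ}. Holmer and Roudenko \cite{HR} conjectured that the second alternative, called grow-up, does not occur.

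On $\R^d\times\T$, Luo \cite{Luo} identified the blow-up threshold by means of the semivirial functional and proved blow-up for data of finite variance. Forcella, Luo and Zhao \cite{FLZ} extended this framework to combined powers. They proved finite time blow-up for $d\geq3$ and data which are radial in $x$ \cite[Thm.~1.4]{FLZ}, with a bound on the rate \cite[Thm.~1.7]{FLZ}. For general data they obtained the alternative between blow-up and grow-up \cite[Thm.~1.6]{FLZ}.

There has been much recent progress on the Euclidean problem. Yang \cite{Yang} proved the Holmer--Roudenko conjecture for the cubic NLS on $\R^3$, using a virial multiplier built from the one-dimensional marginals of the mass. Liu and Yang \cite{LY} extended this to $0<s_c\leq\frac12$ in dimensions at least two, and X.~Liu \cite{XLiu} settled the mass-critical case with negative energy by a different argument. The method of \cite{Yang,LY} needs the nonlinearity to be at most mass-critical on hyperplanes, see \cite[Rem.~3.3]{LY}. In our setting this reads $q\leq\frac4d$, which excludes the whole range \eqref{range}, and the waveguide is singled out as an open direction in \cite[Sec.~1.4]{LY}. Here we treat the whole range \eqref{range}.

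\subsection{Main results}
Let $\X$ be $\R^d\times\T$ or $\R^{d+1}$, and let $x\in\R^\nu$ denote the non-compact variables, so that $\nu=d$ or $\nu=d+1$. The mass, the energy and the (semi)virial functional are
\begin{gather*}
M(u)=\|u\|_2^2,\qquad E(u)=\frac12\|\nabla u\|_2^2+\frac{\mu}{p+2}\|u\|_{p+2}^{p+2}-\frac1{q+2}\|u\|_{q+2}^{q+2},\\
Q(u)=\|\nabla_xu\|_2^2+\frac{\mu p\nu}{2(p+2)}\|u\|_{p+2}^{p+2}-\frac{q\nu}{2(q+2)}\|u\|_{q+2}^{q+2}.
\end{gather*}
Following \cite{FLZ}, for $c,\omega>0$ we set $S_\omega=E+\frac\omega2M$ and
\[
m_c:=\inf\{E(u):M(u)=c,\ Q(u)=0\},\qquad \gamma_\omega:=\inf\{S_\omega(u):u\neq0,\ Q(u)=0\}.
\]
The maximal interval of existence of a solution is denoted by $I_{\max}=(-T_{\min},T_{\max})$.

\begin{theorem}[Finite time blow-up below the ground state]\label{thm blowup}
Assume \eqref{range} and let $u_0\in H^1(\X)$ satisfy $Q(u_0)<0$ and
\[
E(u_0)<m_{M(u_0)}\qquad\text{or}\qquad S_\omega(u_0)<\gamma_\omega\quad\text{for some $\omega>0$}.
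\]
Then the solution of \eqref{nls} with $u(0)=u_0$ blows up in finite time in both time directions. In particular, this holds whenever $E(u_0)<0$.
\end{theorem}

Hence the grow-up alternative in \cite[Thm.~1.6]{FLZ} never occurs. Together with the scattering result \cite[Thm.~1.8]{FLZ}, the sign of $Q(u_0)$ decides between scattering and finite time blow-up for all $H^1$-data below the thresholds of \cite{FLZ}. Theorem \ref{thm blowup} follows from a statement which involves no threshold.

\begin{theorem}[The semivirial of a global solution]\label{thm virial}
Assume \eqref{range}. Every $H^1(\X)$-solution of \eqref{nls} with $T_{\max}=\infty$ satisfies
\[
\liminf_{T\to\infty}\frac1{T^2}\int_0^T(T-t)\,Q(u(t))\,dt\geq0.
\]
\end{theorem}

For a single power on Euclidean space we obtain the full intercritical range.

\begin{corollary}[The Euclidean problem]\label{cor}
Consider \eqref{nls} with $\mu=0$ on $\R^\nu$, where $\nu\geq1$ and $s:=\frac\nu2-\frac2q\in(0,1)$. Let $U$ be the positive ground state of $-\Delta U+U=U^{q+1}$. If $u_0\in H^1(\R^\nu)$ satisfies
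\[
M(u_0)^{\frac{1-s}s}E(u_0)<M(U)^{\frac{1-s}s}E(U)\qquad\text{and}\qquad Q(u_0)<0,
\]
then $I_{\max}$ is bounded. This applies to every $u_0\neq0$ with $E(u_0)\leq0$.
\end{corollary}

For $\nu\geq2$ and $s\leq\frac12$ this is due to \cite{Yang,LY}. We quote these papers for $s=\frac12$, and our proof covers all other cases. Our last result holds for all solutions, without a sign condition.

\begin{theorem}[A universal bound and the blow-up rate]\label{thm rate}
Assume \eqref{range} and let $\frac1{2-s_c}<\beta<1$. Let $u$ be an $H^1(\X)$-solution of \eqref{nls}. If $0<\tau\leq1$ and $[t-2\tau,t+2\tau]\subset I_{\max}$, then
\begin{equation}\label{universal}
\frac1\tau\int_{t-\tau}^{t+\tau}\|\nabla u(s)\|_2^2\,ds\leq C\tau^{-2\beta},\qquad C=C(d,p,q,\beta,M(u),E(u)).
\end{equation}
In particular, if $T_{\max}<\infty$, then for $t$ close to $T_{\max}$
\begin{equation}\label{rate}
\int_t^{T_{\max}}(T_{\max}-s)\|\nabla u(s)\|_2^2\,ds\leq C(T_{\max}-t)^{2-2\beta},
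\end{equation}
and $\|\nabla u(t_n)\|_2\leq C(T_{\max}-t_n)^{-\beta}$ along a sequence $t_n\uparrow T_{\max}$.
\end{theorem}

\begin{remark}
On $\R^3$ with $\mu=0$, the ring solutions of Merle, Rapha\"el and Szeftel \cite{MRS} satisfy $\|\nabla u(t)\|_2\sim(T_{\max}-t)^{-1/(2-s_c)}$. So the lower bound on $\beta$ cannot be decreased there. On $\R^3\times\T$ the number $\frac1{2-s_c}=\frac q2$ is the exponent found in \cite[Thm.~1.7]{FLZ} for radial data, while for $d\geq4$ the radial exponent of \cite{FLZ} is smaller than ours. The bound \eqref{universal} fails on $\R^d\times\T$ for $q=\frac4d$ and $\mu=0$, because the $y$-independent solitons have fixed mass, zero energy and arbitrarily large gradient. We do not reach the endpoint $\beta=\frac1{2-s_c}$, and we do not treat the energy-critical power $q=\frac4{d-1}$.
\end{remark}

The proofs rest on the following observation. A virial multiplier $a$ with $\nabla a\leq\Id$ and $\dv a\geq d$ gains $(qd-4)\|\nabla u\|_2^2$, so one of the $d+1$ directions may be given up. Moreover, the condition on $\dv a$ is needed only where the mass is concentrated in dimension at most $2s_c<2$. Lemma \ref{lem convex} produces such a multiplier, of size $O(\sqrt n)$, for any $n$ unit balls. We apply it to points sampled from $|u|^2$, on windows of scales that are selected from the growth of the local mass.

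The use of a bounded multiplier adapted to the mass, with errors made small by averaging, is shared with \cite{Yang,LY}, although the construction is different. The variational problem in Lemma \ref{lem convex} is of the type studied by Gozlan and Juillet \cite{GJ}, and we analyse it with Caffarelli's centered sections \cite{Caffarelli}. The order $\sqrt n$ was suggested by the covering theorem of Alberti, Cs\"ornyei and Preiss \cite{ACP}. The selection of scales adapts the prediction strategies of Drucker \cite{Drucker}, see also \cite{QV}. Random dyadic grids are used as in \cite{NTV}, and the last step of the proof follows \cite{DWZ}.

Section \ref{sec aux} contains two auxiliary lemmas which do not involve the equation. The multiplier is constructed in Section \ref{sec mult}, and the main results are proved in Section \ref{sec proofs}.

\subsection{Notations and preliminaries}
We put $D=d+1$ and write $z$ for a point of $\X$. Functions on $\R^d\times\T$ are identified with functions on $\R^D$ that are periodic in $y$. Balls and convolutions are taken in $\R^D$. Norms, and integrals without a domain, are taken over $\X$. We fix an even function $0\leq\zeta\in C_c^\infty(B(0,1))$ with integral one and set $\zeta_r=r^{-D}\zeta(\cdot/r)$. For a vector field $a$, $\nabla a$ is its Jacobian matrix, measured in the operator norm.

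For the local theory and the conservation of $M$ and $E$ we refer to \cite{Cazenave,TV}. Set
\[
\rho=|u|^2,\qquad j=2\operatorname{Im}(\bar u\nabla u),\qquad P=\frac{2q}{q+2}|u|^{q+2}-\frac{2\mu p}{p+2}|u|^{p+2}.
\]
Then $\pt_t\rho=-\dv j$. For real vector fields $a\in C^1_t(C^3_b(\X))$ we have the virial identity
\begin{equation}\label{virial}
\begin{gathered}
\frac d{dt}\int a\cdot j=\int\pt_ta\cdot j-\int\rho\,\Delta\dv a+\mathcal B(a,u),\\
\mathcal B(a,u):=4\operatorname{Re}\sum_{k,l}\int\pt_la_k\,\pt_ku\,\pt_l\bar u-\int P\dv a.
\end{gathered}
\end{equation}
It is justified for $H^1$-solutions by mollification. Indeed, locally in time $\nabla u$ belongs to the admissible Strichartz spaces (with values in $L^2_y$ on the waveguide), and each of the two powers belongs to the dual of such a space.

We also use the centered maximal function
\[
\cM_\rho g(z)=\sup_{r>0}\frac{\int_{B(z,r)}|g|\rho}{\int_{B(z,r)}\rho}.
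\]
By the Besicovitch covering theorem it is bounded on $L^2(\X,\rho\,dz)$, with a norm depending only on $D$ \cite[Thm.~2.19]{Mattila}. The periodic case follows from the Euclidean one by first bounding the radii and then averaging over many periods. For $\rho\equiv1$ we write $\cM$.

\section{Convex weights and selection of scales}\label{sec aux}

\subsection{A convex weight adapted to finitely many balls}

\begin{lemma}\label{lem convex}
Let $z_1,\dots,z_n\in\R^D$ and $R\geq1$. There is a smooth function $\phi:\R^D\to\R$ such that
\[
|\nabla\phi|\leq R,\qquad 0\leq\nabla^2\phi\leq\Id,\qquad|\nabla^3\phi|+|\nabla^4\phi|\leq C
\]
on $\R^D$, and $\Delta\phi\geq d-C\sqrt n/R$ on $\bigcup_iB(z_i,2)$. Here $C$ depends only on $d$.
\end{lemma}

\begin{proof}
\emph{Step 1: A variational problem.} Let $B_R$ be the closed ball of radius $R$ about the origin. For a continuous convex function $g$ on $B_R$ define
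\[
\psi_g(z)=\min_{z'\in B_R}\Big(\frac12|z-z'|^2+g(z')\Big),\qquad \mathcal L(g)=\frac1n\sum_{i=1}^n\psi_g(z_i)-\frac1{|B_R|}\int_{B_R}g.
\]
The function $\psi_g$ is convex. The function $\frac12|z|^2-\psi_g$ is a maximum of affine functions with slopes in $B_R$, hence convex and $R$-Lipschitz. In particular $0\leq\nabla^2\psi_g\leq\Id$. Bounding the minimum by the average shows that $\mathcal L$ is bounded above. Fix $g$ with $\mathcal L(g)\geq\sup\mathcal L-\frac1{2n}$, and put $\psi=\psi_g$ and $\phi=(\frac12|z|^2-\psi)*\zeta$. Only the lower bound for $\Delta\phi$ remains to be proved.

Fix $i$, and let $\ell$ be any affine function with $\ell(z_i)=\psi(z_i)+1$. Denote its slope by $\xi$ and set $\tilde g=\max\{g,\ell+\frac12|\xi|^2\}$. Then $\psi_{\tilde g}\geq\max\{\psi,\ell\}$. Since $\psi(z'+\xi)\leq\frac12|\xi|^2+g(z')$ on $B_R$, we also have $\tilde g(z')-g(z')\leq(\ell-\psi)_+(z'+\xi)$. Thus $\mathcal L(\tilde g)\leq\mathcal L(g)+\frac1{2n}$ implies
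\begin{equation}\label{dig}
\int_{\R^D}(\ell-\psi)_+\geq\frac{|B_R|}{2n}.
\end{equation}

\emph{Step 2: A large symmetric section.} Let $f(z)=\psi(z_i+z)-\psi(z_i)-\nabla\psi(z_i)\cdot z$. Then $f$ is convex and
\[
f\geq0,\qquad|\nabla f(z)|\leq|z|,\qquad f(z)\geq\tfrac12|z|^2-2R|z|.
\]
The function $\xi\mapsto\int_{\R^D}(1+\xi\cdot z-f(z))_+\,dz$ is therefore finite, differentiable and coercive. Let $\xi$ be a minimizer, and put $G(z)=1+\xi\cdot z-f(z)$ and $S=\{G\geq0\}$. The vanishing of the gradient says that the convex body $S$ has its centroid at the origin. By Minkowski's classical inclusion, $-S/D\subset S$.

For $z\in S$, concavity gives
\[
1=G(0)\geq\tfrac1{D+1}G(z)+\tfrac D{D+1}G(-z/D),
\]
so $G\leq D+1$. Hence \eqref{dig} yields $|S|\geq cR^D/n$. The symmetric convex body
\[
Z=\{z:f(z)+f(-z)\leq2\}
\]
contains $S\cap(-S)\supset-S/D$ and is contained in $B(0,5R)$. By John's theorem, $Z$ contains a centered ellipsoid of volume at least $cR^D/n$. Its semiaxes $\alpha_1\leq\dots\leq\alpha_D\leq5R$ satisfy $\alpha_2^2(5R)^{D-2}\geq cR^D/n$, and so $\alpha_2\geq cR/\sqrt n$.

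\emph{Step 3: Conclusion.} Let $e$ be a unit vector along one of the $d$ longest axes. For $|z|\leq3$ we have
\[
2\geq f(\pm\alpha_2e)\geq\nabla f(z)\cdot(\pm\alpha_2e-z),
\]
whence $|\pt_ef(z)|\leq11/\alpha_2$. It follows that $\pt_e^2\phi\geq1-C/\alpha_2$ on $B(z_i,2)$. We sum over these $d$ orthogonal directions and use the convexity of $\phi$ in the remaining one.
\end{proof}

\subsection{Selection of scales}\label{sub select}
From now on fix $\sigma\in(1,2)$, and put $\delta=(2-\sigma)/5$ and $\sigma_i=\sigma+i\delta$ for $1\leq i\leq4$. Fix a smooth function $\chi:\R\to[0,1]$ which equals $1$ on $(-\infty,\sigma_1]$ and $0$ on $[\sigma_2,\infty)$. For integers $W_0,L\geq1$ let
\[
\mathcal W=\{W_0,2W_0,\dots,2^{L-1}W_0\},\qquad \oW=2^LW_0,\qquad \Av_W=\frac1L\sum_{W\in\mathcal W}.
\]
We consider real sequences $(h_k)_{k\geq0}$ with
\begin{equation}\label{h}
|h_0|\leq C_0,\qquad 0\leq h_{k+1}-h_k\leq D+1,
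\end{equation}
where $C_0=C_0(d)\geq2$. Given $0<\theta\leq\ld\leq1$, define
\begin{equation}\label{weights}
\begin{gathered}
s_{k,W}=\frac{h_{k+W}-h_k}W,\qquad\chi_k=\Av_W\chi(s_{k,W}),\qquad g_k=\sigma k-h_k,\\
\theta_k=\frac{\theta e^{\ld g_k}}{1+e^{\ld g_k}},\qquad\Sigma_k=\sum_{i<k}\theta_i\chi_i,\qquad w_k=\theta_ke^{-\Sigma_k}.
\end{gathered}
\end{equation}
In the application $s_{k,W}$ is the dimension of the mass on a window of $W$ dyadic scales. Part (ii) below says that a low dimension on one window predicts a low dimension on the next. In this subsection and in Section \ref{sec mult}, the constants $c,C$ depend only on $d$ and $\sigma$.

\begin{lemma}\label{lem select}
Let $\eta\in(0,1)$ and $W_0\geq1$. Choose successively $L$ large enough, $\ld$ small enough and $\theta$ small enough. Then there is $\Gamma<\infty$ such that every sequence with \eqref{h} and $\sum_kw_k<\infty$ satisfies:
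\begin{itemize}
\item[(i)] $\sum_kw_k\leq C$ and $\sum_kw_k\chi_k\leq1+\eta$.
\item[(ii)] $\sum_kw_k\Av_W\big[\chi(s_{k,W})\one_{\{s_{k+W,W}>\sigma_3\}}\big]\leq\eta$.
\item[(iii)] If $\sup_kg_k>\Gamma$, then $\sum_kw_k\chi_k\geq1-\eta$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $\sum_kw_k\chi_k=\sum_ke^{-\Sigma_k}(\Sigma_{k+1}-\Sigma_k)$ and the increments are at most $\theta$,
\begin{equation}\label{riemann}
1-e^{-\Sigma_\infty}\leq\sum_kw_k\chi_k\leq e^\theta.
\end{equation}
Put $\cS=\sum_kw_k$ and $\tau=\oW(\theta/\ld+\ld\cS)$. We have $w_0\leq\theta$ and $|w_{k+1}-w_k|\leq C\ld w_k$. Summation by parts gives, for bounded sequences $(c_k)$,
\begin{equation}\label{shift}
\Big|\sum_kw_k(c_{k+l}-c_k)\Big|\leq C\tau\sup_k|c_k|,\qquad0\leq l\leq\oW.
\end{equation}

(i) Let $\Theta_k=\log(1+e^{\ld g_k})$. Since $g_{k+1}-g_k=\sigma-s_{k,1}$, Taylor's formula yields
\[
\frac\theta\ld(\Theta_{k+1}-\Theta_k)\leq\theta_k(\sigma-s_{k,1}+C\ld).
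\]
Multiply by the non-increasing factor $e^{-\Sigma_k}$ and sum by parts. As $\Theta_k\geq0$, the left-hand side sums to at least $-\frac\theta\ld\Theta_0\geq-C\theta/\ld$. Hence $\sum_kw_ks_{k,1}\leq\sigma\cS+C\tau$. By \eqref{shift} the same bound holds with $s_{k,W}$, $W\in\mathcal W$, in place of $s_{k,1}$. Using $s\geq\sigma_1(1-\chi(s))$ for $s\geq0$ and \eqref{riemann}, we obtain $\delta\cS\leq2e^\theta+C\tau$. If $\oW\ld$ and $\oW\theta/\ld$ are small, it follows that $\cS\leq C$ and that $\tau$ is as small as we wish.

(ii) As $s_{k,2W}$ is the mean of $s_{k,W}$ and $s_{k+W,W}$,
\[
\tfrac14(s_{k,W}-s_{k+W,W})^2=\tfrac12s_{k,W}^2+\tfrac12s_{k+W,W}^2-s_{k,2W}^2.
\]
We multiply by $w_k$, sum in $k$ and apply \eqref{shift}. The sum over $W\in\mathcal W$ then telescopes, and
\[
\sum_kw_k\Av_W(s_{k,W}-s_{k+W,W})^2\leq C(L^{-1}+\tau).
\]
Every term that contributes to (ii) has $s_{k+W,W}-s_{k,W}\geq\delta$, which proves the claim.

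(iii) Let $g_n>\Gamma>C_0$, and let $n_0<n$ be the last index before $n$ with $g_{n_0}\leq C_0$. The increments of $g$ are at most $2$. Therefore $n-n_0\geq(\Gamma-C_0)/2$, and for $n_0\leq k\leq n$ we have $g_k\geq0$ and $\theta_k\geq\theta/2$. Since $g_n\geq g_{n_0}$,
\[
\sigma_1\sum_{k=n_0}^{n-1}(1-\chi_k)\leq\Av_W\sum_{k=n_0}^{n-1}s_{k,W}\leq h_{n+\oW}-h_{n_0}\leq\sigma(n-n_0)+C\oW.
\]
Thus $\Sigma_\infty\geq\frac\theta2\big(c(\Gamma-C_0)-C\oW\big)$. For large $\Gamma$ we conclude by \eqref{riemann}.
\end{proof}

\section{Construction of the virial multiplier}\label{sec mult}
The goal of this section is the following result.

\begin{proposition}[An adapted multiplier]\label{prop}
Let $\sigma\in(1,2)$ and $\vare\in(0,1)$. There are $\Lambda<\infty$ and $r_*\in(0,1)$, depending only on $d,\sigma,\vare$, with the following property. For every dyadic number $r_0\leq r_*$ and every solution $u$ of mass $M>0$ there is a vector field $a\in C(I_{\max};C_b^1(\X))$ such that:
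\begin{itemize}
\item[(i)] $|a|\leq r_0$ and $|\nabla a|\leq1+\vare$.
\item[(ii)] At each $(t,z)$, either $\dv a(t,z)\geq d-\vare$, or
\begin{equation}\label{morrey}
\int_{B(z,r)}\rho(t)\leq\Lambda M(r/r_0)^\sigma\qquad\text{for all }0<r\leq r_0.
\end{equation}
\item[(iii)] If $r_0\|u(t)\|_{H^1}^2\leq M$, then $|\nabla a(t)|\leq\vare$.
\item[(iv)] The function $J(t)=\int a\cdot j$ satisfies, for $t_1<t_2$ in $I_{\max}$,
\[
J(t_2)-J(t_1)\leq\int_{t_1}^{t_2}\big(\mathcal B(a,u)+\vare\|\nabla u\|_2^2\big)\,dt.
\]
\end{itemize}
\end{proposition}

The parameters will be chosen in the order $\eta,W_0,L,\ld,l_0,\theta$. Here $\eta,\ld,\theta$ are small, $W_0,L,l_0$ are large integers, and $r_*=2^{-l_0}$. The letter $C_*$ denotes constants which may depend on $d,\sigma,\eta,W_0,L$, but on nothing else.

\subsection{Local masses}
Let $r_k=2^{-k}r_0$ and $\kappa_k(z)=(1+|z|^2/r_k^2)^{-(D+1)/2}$. For $k\geq0$ define
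\[
\fm_k=2^{-Dk}+M^{-1}\kappa_k*\rho,\qquad h_k=-\log_2\fm_k.
\]
Then \eqref{h} holds at each $(t,z)$. We have $|\nabla^lh_k|\leq C_lr_k^{-l}$ for $l\geq1$. In particular, $\fm_k$ varies by a bounded factor on balls of radius comparable to $r_k$. Since $\fm_k\geq2^{-Dk}$ and $j\in C_tL^1$, we also have $h_k\in C^1_tC_b^l$ for all $l$. We define the quantities \eqref{weights} pointwise from this sequence.

For $i\geq k$ and $z,z''\in\R^D$,
\begin{equation}\label{conv}
\int_{B(z,2r_k)}\kappa_i(z'-z'')\,dz'\leq Cr_i^D\kappa_k(z-z''),\qquad\text{and hence}\qquad\int_{B(z,2r_k)}\fm_i\leq Cr_i^D\fm_k(z).
\end{equation}
For $|z-z''|\leq4r_k$ this follows by integrating over $\R^D$. Otherwise the left-hand side is at most $Cr_k^D(r_i/|z-z''|)^{D+1}$, which again suffices.

Since $\sigma_1<2\leq D$, the H\"older and Sobolev inequalities give $\kappa_k*\rho\leq Cr_k^{\sigma_1}\|u\|_{H^1}^2$. Consequently
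\begin{equation}\label{decay}
2^{g_k}=2^{\sigma k}\fm_k\leq C2^{-\delta k}\big(1+r_0\|u\|_{H^1}^2/M\big).
\end{equation}
As $w_k\leq\theta e^{\ld g_k}$, the series $\sum_kw_k$ converges uniformly on compact time intervals, and Lemma \ref{lem select} applies at every point. Differentiating \eqref{weights} we find
\begin{equation}\label{dw}
|\nabla w_k|\leq(C\ld+C_*\theta)r_k^{-1}w_k\leq r_k^{-1}w_k,\qquad|\nabla^lw_k|\leq C_*r_k^{-l}w_k\quad(l=2,3).
\end{equation}

\subsection{Definition of the multiplier}
Fix $k\geq0$ and $W\in\mathcal W$, and write
\[
K=2^W,\qquad R=r_{k+W},\qquad\ell=r_{k+2W}=R/K,\qquad n=\lceil K^{\sigma_4}\rceil.
\]
Given points $z_1,\dots,z_l$ with $1\leq l\leq n$, round the vectors $(z_i-z_1)/\ell$ to the lattice $D^{-1/2}\Z^D$, with errors at most one. For each of the countably many resulting configurations, fix a function $\phi$ from Lemma \ref{lem convex} with gradient bound $\eta K$. Put
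\[
\Phi(z;z_1,\dots,z_l)=\ell\,(\nabla\phi)\big((z-z_1)/\ell\big),
\]
and put $\Phi=0$ for $l=0$. The function $\Phi$ is Borel measurable and invariant under simultaneous translation of its arguments. It satisfies
\[
|\Phi|\leq\eta R,\qquad0\leq\nabla_z\Phi\leq\Id,\qquad|\nabla_z^m\Phi|\leq C\ell^{1-m}\quad(m=2,3),
\]
and $\nabla_z\Phi$ is symmetric. Since $\sigma_4<2$, for large $W_0$ we have $\dv_z\Phi\geq d-\eta$ whenever $|z-z_i|\leq\ell$ for some $i$.

For $z'\in\R^D$ consider the measure
\[
d\pi_{z'}(z'')=c\,\one_{B(z',2R)}(z'')\,\frac{\fm_{k+2W}(z'')}{\ell^D\,\fm_{k+W}(z')}\,dz''.
\]
By \eqref{conv} we can fix $c$ so that its total mass $|\pi_{z'}|$ is at most one. We make $n$ independent draws from $\pi_{z'}$, each draw being void with probability $1-|\pi_{z'}|$, and average $\Phi$. Explicitly,
\[
b_{k,W}(z)=\int_{\R^D}\zeta_R(z-z')\sum_{l=0}^n\binom nl(1-|\pi_{z'}|)^{n-l}\int_{(\R^D)^l}\Phi(z;z_1,\dots,z_l)\,d\pi_{z'}^{\otimes l}\,dz'.
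\]
Let $H_{k,W}(z)$ be the same average of $\nabla_z\Phi$. Derivatives in $z$ fall only on $\zeta_R$ and $\Phi$, so
\begin{equation}\label{b}
|b_{k,W}|\leq\eta r_{k+W},\qquad|\nabla b_{k,W}-H_{k,W}|\leq C\eta,\qquad0\leq H_{k,W}\leq\Id.
\end{equation}
Suppose that $s_{k+W,W}(z)\leq\sigma_3$. For $|z'-z|\leq R$ we then have
\[
\pi_{z'}(B(z,\ell))\geq c\,\frac{\fm_{k+2W}(z)}{\fm_{k+W}(z)}\geq cK^{-\sigma_3}.
\]
The probability that no draw falls in $B(z,\ell)$ is thus at most $\exp(-cK^\delta)$, which is less than $\eta$ for large $W_0$. Hence
\begin{equation}\label{trace}
s_{k+W,W}(z)\leq\sigma_3\quad\Longrightarrow\quad\operatorname{tr}H_{k,W}(z)\geq d-C\eta.
\end{equation}

We now define
\[
a_k=w_k\Av_W\big[\chi(s_{k,W})\,b_{k,W}\big],\qquad a=\sum_{k\geq0}a_k.
\]
The construction commutes with translations of $\rho$, so $a_k$ is a vector field on $\X$. It belongs to $C^1_tC^3_b$. From \eqref{dw}, \eqref{b} and $|\nabla s_{k,W}|\leq C/r_{k+W}$ we obtain
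\begin{equation}\label{da}
\Big|\nabla a_k-w_k\Av_W\big[\chi(s_{k,W})H_{k,W}\big]\Big|\leq C\eta w_k,\qquad|\nabla^la_k|\leq C_*w_kr_k^{1-l}\quad(l=2,3).
\end{equation}
In particular $|\nabla a_k|\leq Cw_k$, and the series for $a$ converges in $C_b^1$, locally uniformly in time.

\subsection{The error terms in the virial identity}

\begin{lemma}\label{lem bilap}
If $W_0$ is large enough, then $\sum_k\int\rho\,|\Delta\dv a_k|\leq C_*\theta\|\nabla u\|_2^2$.
\end{lemma}

\begin{proof}
The field $a_k$ is supported in the union over $W\in\mathcal W$ of the sets $A=\{s_{k,W}\leq\sigma_2\}$. Fix $W$, let $K=2^W$ and $r=r_{k+W}$, and let $A'$ be the $r$-neighbourhood of $A$. On $A'$ we have $\fm_k\leq CK^{\sigma_2}\fm_{k+W}$.

Put $u_k=u-\zeta_{r_k}*u$. Then $\rho\leq2\zeta_{r_k}*\rho+2|u_k|^2$, and \eqref{conv} gives
\[
\fm_{k+W}\leq CK^{-D}\fm_k+2M^{-1}\kappa_{k+W}*|u_k|^2.
\]
Since $\sigma_2<D$, the first term on the right can be absorbed on $A'$ when $W_0$ is large. Therefore
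\[
\int_A\rho\leq Cr^{-D}\int_{A'}M\fm_{k+W}\leq C\|u_k\|_2^2.
\]
By \eqref{da} and $w_k\leq\theta$, the sum in question is at most $C_*\theta\sum_kr_k^{-2}\|u_k\|_2^2$. The claim now follows from Plancherel's theorem, because $|1-\widehat\zeta(\xi)|\leq C\min\{1,|\xi|^2\}$.
\end{proof}

\begin{lemma}\label{lem time}
If $r_0\leq2^{-l_0}$ is dyadic, then for every $k_1\geq0$
\[
\sum_{k\leq k_1}\int\pt_ta_k\cdot j\leq\big(C\eta+C_*2^{-l_0/4}+C_*\sqrt{\theta l_0}\big)\|\nabla u\|_2^2.
\]
\end{lemma}

\begin{proof}
Fix $t$. In this proof $\|\cdot\|$ and $\la\cdot,\cdot\ra$ refer to $L^2(\X,\rho\,dz)$. Write $j=\rho v$, so that $\|v\|\leq2\|\nabla u\|_2$. We repeatedly use
\[
\sum_kw_k\leq C,\qquad\sum_kw_k^2\leq C\theta.
\]

\emph{Step 1: A kernel representation.} The value $a_k(z)$ depends only on the restrictions of $h_0,\dots,h_{k+\oW}$ to $B(z,3r_k)$. By the chain rule,
\[
\pt_ta_k(z)=\sum_{i\leq k+\oW}\int_{\R^D}\pt_th_i\,d\Upsilon_{k,i,z},
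\]
where the vector measures $\Upsilon_{k,i,z}$ are supported in this ball and have total variation at most $C_*r_kw_k(z)$. Indeed, $|\Phi|\leq r_k$ and $n\leq C_*$. Moreover, $\log w_k$, $\chi(s_{k,W})$ and the logarithm of the density of $\pi_{z'}$ have derivatives bounded by $C_*$ with respect to each value of each $h_i$. By the continuity equation,
\[
\pt_th_i(z)=-\frac1{M\fm_i(z)\log2}\int_{\R^D}(\nabla\kappa_i)(z'-z)\cdot v(z')\rho(z')\,dz'.
\]
We have $|\nabla^l\kappa_i(z)|\leq C(r_i+|z|)^{-l}\kappa_i(z)$ for $l=1,2$. For $i\leq k+\oW$, the functions $\kappa_i$, $\fm_i$ and $r_i+|\cdot|$ vary by at most a factor $C_*$ on sets of diameter $Cr_k$. Hence $\pt_ta_k=\cT_kv$, where
\[
\cT_kg(z)=\int_{\R^D}\cK_k(z,z')g(z')\rho(z')\,dz'
\]
and the matrix kernel satisfies
\begin{equation}\label{kernel}
|\cK_k(z,z')|+r_k|\nabla_{z'}\cK_k(z,z')|\leq C_*w_k(z)\sum_{i\leq k+\oW}\frac{r_k}{r_i+|z-z'|}\,\frac{\kappa_i(z-z')}{M\fm_i(z)}.
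\end{equation}
Since $\kappa_i$ is radially decreasing, $\kappa_i*(|g|\rho)\leq M\fm_i\,\cM_\rho g$. Thus
\begin{equation}\label{Tmax}
|\cT_kg|\leq C_*w_k\,\cM_\rho g.
\end{equation}
The same computation applies to the curve $s\mapsto\rho(\cdot-se)$, whose current at $s=0$ is $\rho e$. As the construction commutes with translations, we get
\begin{equation}\label{Tconst}
\cT_ke=-(\nabla a_k)e\qquad\text{for constant vectors $e$}.
\end{equation}

\emph{Step 2: A martingale decomposition.} Let $\xi$ be uniformly distributed in $[0,2\pi)^D$. For $m\geq-l_0$ consider the grid of cubes with vertices in $\xi+2\pi r_m\Z^D$. These grids are nested and $2\pi$-periodic, since $r_m=2^{-m}r_0\leq1$ is dyadic. Let $v_m$ be the conditional expectation of $v$ on the $m$-th grid with respect to $\rho\,dz$. Put
\[
v^*=\sup_m|v_m|,\qquad v_k^\pm=v_{k\pm l_0}.
\]
Doob's inequality and the orthogonality of martingale differences give
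\begin{equation}\label{mart}
\|v^*\|\leq2\|v\|,\qquad\sum_{k\geq0}\|v_k^+-v_k^-\|^2\leq2l_0\|v\|^2.
\end{equation}
We split
\[
\cT_kv=\cT_k(v-v_k^+)+\cT_k(v_k^+-v_k^-)+\big[\cT_kv_k^-+(\nabla a_k)v_k^-\big]-(\nabla a_k)v_k^-.
\]
Let $X_1,\dots,X_4$ be the sums over $k\leq k_1$ of the inner products of these four terms with $v$.

\emph{Step 3: Estimates.} On each cube of the grid $k+l_0$, the function $v-v_k^+$ has $\rho$-mean zero, and the $\rho$-integral of its modulus is at most twice that of $|v|$. On each such cube we subtract from $\cK_k(z,\cdot)$ its value at the center. Then \eqref{kernel} gives $|\cT_k(v-v_k^+)|\leq C_*2^{-l_0}w_k\cM_\rho v$, and so
\[
|X_1|\leq C_*2^{-l_0}\|v\|^2.
\]
By \eqref{Tmax}, the Cauchy--Schwarz inequality in $k$ and \eqref{mart},
\[
|X_2|\leq C_*\sqrt\theta\,\Big(\sum_k\|\cM_\rho(v_k^+-v_k^-)\|^2\Big)^{1/2}\|v\|\leq C_*\sqrt{\theta l_0}\,\|v\|^2.
\]

By \eqref{Tconst}, the third term at the point $z$ equals $\cT_k(v_k^--v_k^-(z))(z)$. Let $d_k(z)$ be the distance from $z$ to the boundary of its cube in the grid $k-l_0$. The function $v_k^--v_k^-(z)$ vanishes on $B(z,d_k(z))$, and
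\[
\frac{r_k}{r_i+d_k}\leq\Big(\frac{r_k}{r_i}\Big)^{3/4}\Big(\frac{r_k}{d_k}\Big)^{1/4}.
\]
Hence \eqref{kernel} yields
\[
|X_3|\leq C_*\big\la\Xi|v|,\cM_\rho v^*+v^*\big\ra\leq C_*\|\Xi v\|\,\|v\|,\qquad\Xi:=\sum_kw_k(r_k/d_k)^{1/4}.
\]
For every $z$ we have $\mathbb E_\xi(r_k/d_k(z))^{1/2}\leq C2^{-l_0/2}$. The weights do not depend on $\xi$, so $\mathbb E_\xi\Xi(z)^2\leq C2^{-l_0/2}$. We can therefore fix $\xi$ such that
\[
|X_3|\leq C_*2^{-l_0/4}\|v\|^2.
\]

Finally, in $X_4=-\sum_k\la(\nabla a_k)v_k^-,v\ra$ we write $v=v_k^-+(v_k^+-v_k^-)+(v-v_k^+)$.
Since $H_{k,W}\geq0$, the first part contributes at most $C\eta\|v^*\|^2$ by \eqref{da}. The second contributes at most $C\sqrt{\theta l_0}\|v\|^2$ by \eqref{mart}. For the third, note that $v_k^-$ is constant on each cube of the grid $k+l_0$. By \eqref{dw} and \eqref{da}, $\nabla a_k(z)$ differs from its value at the center of that cube by at most $C_*2^{-l_0}w_k(z)$. Using the vanishing mean of $v-v_k^+$ again, this part contributes at most $C_*2^{-l_0}\la v^*,|v|+v^*\ra$. Adding the four estimates completes the proof.
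\end{proof}

\subsection{Proof of Proposition \ref{prop}}
Take $\eta$ small compared with $\vare$. Part (i) follows from \eqref{b}, \eqref{da} and Lemma \ref{lem select} (i).

If $\sup_kg_k(t,z)>\Gamma$, then \eqref{trace}, \eqref{da} and Lemma \ref{lem select} give
\[
\dv a(t,z)\geq(d-C\eta)(1-2\eta)-C\eta\geq d-\vare.
\]
Otherwise $\int_{B(z,r_k)}\rho\leq CM\fm_k(z)\leq C2^\Gamma M2^{-\sigma k}$ for all $k\geq0$, which implies \eqref{morrey}. This proves (ii).

Under the hypothesis of (iii), \eqref{decay} gives $|\nabla a|\leq C\sum_kw_k\leq C\theta/\ld$. This is at most $\vare$ for small $\theta$.

For (iv) we integrate \eqref{virial} in time with the multiplier $\sum_{k\leq k_1}a_k$. By Lemmas \ref{lem bilap} and \ref{lem time}, the first two terms on the right add up to at most $\vare\|\nabla u\|_2^2$, provided $l_0$ is large and then $\theta$ is small. The remaining terms involve only the multiplier and its gradient, so we may let $k_1\to\infty$.\qed

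\section{Blow-up and its rate: Proof of the main results}\label{sec proofs}
Let $u\neq0$ be a solution and put $N(t)=\|\nabla u(t)\|_2$. Fix $\sigma\in(2s_c,2)$ and set $\alpha=\frac{2\sigma}{\sigma-2s_c}$. In this section $C$ may depend on $d,p,q,\sigma,M(u),E(u)$, and $C_\vare$ may depend on $\vare$ as well. Conservation of mass and energy, together with $|u|^{p+2}\leq\vare|u|^{q+2}+C_\vare|u|^2$, gives
\begin{equation}\label{energy}
\int|P|\leq C(N^2+1),\qquad\|u\|_{p+2}^{p+2}\leq\vare N^2+C_\vare,\qquad\frac{2q}{q+2}\|u\|_{q+2}^{q+2}\geq(q-\vare)N^2-C_\vare.
\end{equation}

\subsection{A differential inequality}
The next lemma is proved by Hedberg's argument \cite{Hedberg}.

\begin{lemma}\label{lem hedberg}
Let $f\in H^1(\X)$ and $\ell,\vartheta>0$. Let $G$ be the set of all $z$ such that $\int_{B(z,r)}|f|^2\leq\vartheta^2r^{2s_c}$ for all $r\leq\ell$. Then
\[
\int_G|f|^{q+2}\leq C\vartheta^q\big(\|\nabla f\|_2^2+\ell^{-2}\|f\|_2^2\big).
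\]
\end{lemma}

\begin{proof}
For almost every $z$, the value $f(z)$ differs from the mean of $f$ on $B(z,r)$ by at most $Cr\cM(\nabla f)(z)$. Since $2s_c-D=-4/q$, for almost every $z\in G$ and all $r\leq\ell$ we get
\[
|f(z)|\leq C_1r\cM(\nabla f)(z)+C_1\vartheta r^{-2/q}.
\]
If $|f(z)|\geq2C_1\vartheta\ell^{-2/q}$, choose $r$ with $|f(z)|=2C_1\vartheta r^{-2/q}$. This gives $|f(z)|^{q+2}\leq C\vartheta^q\cM(\nabla f)(z)^2$. Otherwise $|f(z)|^{q+2}\leq C\vartheta^q\ell^{-2}|f(z)|^2$. The claim follows by integration.
\end{proof}

\begin{lemma}\label{lem ode}
Let $c_0=(qd-4)/2>0$ and let $\vare$ be sufficiently small. For every dyadic $r\leq r_*(\vare)$ there are continuous functions $J_r,F_r$ on $I_{\max}$ such that $|J_r|\leq CrN$, $J_r'\leq F_r$ in the sense of distributions, and
\begin{align}
F_r&\leq C(N^2+1),\label{F1}\\
F_r&\leq-c_0N^2+C_\vare r^{-\alpha},\label{F2}\\
F_r&\leq C\vare(N^2+1)\qquad\text{at times when }r(N^2+M)\leq M.\label{F3}
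\end{align}
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop} with $r_0=r$, and put $J_r=J$ and $F_r=\mathcal B(a,u)+\vare N^2$. The bound on $J_r$, \eqref{F1} and \eqref{F3} follow from parts (i) and (iii) of the proposition and from \eqref{energy}.

Let $G$ be the set where \eqref{morrey} holds at time $t$. Its points satisfy the hypothesis of Lemma \ref{lem hedberg} with $\vartheta^q=\vare$ and $\ell=c_\vare r^{\alpha/2}\leq r$, for a small constant $c_\vare>0$. Outside $G$ we have $\dv a\geq d-\vare$, and $|\dv a|\leq C$ everywhere. Therefore
\begin{align*}
F_r&\leq(4+5\vare)N^2-(d-\vare)\frac{2q}{q+2}\|u\|_{q+2}^{q+2}+C\int_G|u|^{q+2}+C\|u\|_{p+2}^{p+2}\\
&\leq(4-qd+C\vare)N^2+C_\vare r^{-\alpha}.
\end{align*}
This gives \eqref{F2} for small $\vare$.
\end{proof}

\subsection{Proof of Theorem \ref{thm rate}}
The number $\frac\alpha{2+\alpha}=\frac\sigma{2(\sigma-s_c)}$ runs through $(\frac1{2-s_c},1)$ as $\sigma$ runs through $(2s_c,2)$. Choose $\sigma$ so that it equals $\beta$, and fix $\vare$ in Lemma \ref{lem ode}. Let $\psi$ be a cut-off in time which equals one on $[t-\tau,t+\tau]$, is supported in $[t-2\tau,t+2\tau]$, and satisfies $0\leq\psi\leq1$ and $|\psi'|\leq C/\tau$. Testing $J_r'\leq-c_0N^2+Cr^{-\alpha}$ with $\psi^2$, we obtain
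\[
c_0\int_\R\psi^2N^2\leq2\int_\R\psi\psi'J_r+C\tau r^{-\alpha}\leq\frac{c_0}2\int_\R\psi^2N^2+\frac{Cr^2}\tau+C\tau r^{-\alpha}.
\]
A dyadic $r\leq r_*$ comparable to $r_*\tau^{2/(2+\alpha)}$ gives \eqref{universal}.

If $T_{\max}<\infty$, then \eqref{universal} shows that for small $s>0$
\[
\int_{T_{\max}-2s}^{T_{\max}-s}N^2\leq Cs^{1-2\beta}.
\]
This provides the sequence $(t_n)$, and \eqref{rate} follows by dyadic summation.\qed

\subsection{Proof of Theorem \ref{thm virial}}
Assume $T_{\max}=\infty$. By \eqref{universal} with $\tau=1$,
\begin{equation}\label{mean}
\int_0^TN^2\,dt\leq CT\qquad\text{for all large $T$}.
\end{equation}

\emph{Step 1: Large values of $N$ are negligible.} We claim that for each small $\vare>0$ there is $N_*<\infty$ such that
\begin{equation}\label{ui}
\limsup_{T\to\infty}\frac1T\int_0^TN^2\one_{\{N>N_*\}}\,dt\leq C\vare.
\end{equation}
Let $n=\lceil1/\vare\rceil$ and $N_0=1$. For $l=1,\dots,n$, choose first a dyadic $r^{(l)}\leq r_*$ with $r^{(l)}(N_{l-1}^2+M)\leq M$. Then use \eqref{F2} to choose $N_l>N_{l-1}$ such that $F_{r^{(l)}}\leq-\frac{c_0}2N^2$ whenever $N>N_l$.

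At any time, $N\in(N_{l-1},N_l]$ holds for at most one index $l$. For this index we use \eqref{F1}. For every other index, either \eqref{F3} applies or $F_{r^{(l)}}\leq0$. With $N_*=N_n$, the average $\bar J=\frac1n\sum_lJ_{r^{(l)}}$ thus satisfies
\[
\bar J'\leq C\vare(N^2+1)-\frac{c_0}2N^2\one_{\{N>N_*\}}.
\]
By \eqref{mean} there is $T'\in[T,2T]$ with $N(T')\leq C$, and hence $|\bar J(T')|\leq C$. Integrating over $[0,T']$ proves \eqref{ui}.

\emph{Step 2: The exterior potential energy.} Let $R=AT$, where $A\geq1$ will be fixed below. The continuity equation, tested with a cut-off in $x$, and \eqref{mean} give
\[
\sup_{0\leq t\leq T}\int_{|x|\geq R}\rho(t)\leq\int_{|x|\geq R/2}\rho(0)+\frac CR\int_0^TN\,dt\leq o(1)+\frac CA\qquad(T\to\infty).
\]
Both powers are energy-subcritical. By the H\"older and Sobolev inequalities we can therefore fix $A$, depending on $\vare$ and $N_*$, such that for large $T$ we have $\int_{|x|\geq R}|P|\leq\vare$ at all times $t\leq T$ with $N(t)\leq N_*$. At the other times we use \eqref{energy} and \eqref{ui}. Thus, for all large $T$,
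\begin{equation}\label{ext}
\int_0^T\int_{|x|\geq R}|P|\,dz\,dt\leq C\vare T.
\end{equation}

\emph{Step 3: Conclusion.} Let $\vartheta$ be smooth and non-increasing, with $\vartheta=1$ on $[0,1]$ and $\vartheta=0$ on $[2,\infty)$. Put
\[
\phi_R(x)=\int_0^{|x|}s\,\vartheta(s/R)\,ds,\qquad V(t)=\int\phi_R\,\rho(t).
\]
Then $\phi_R=\frac12|x|^2$ for $|x|\leq R$, and $-C\,\Id\leq\nabla_x^2\phi_R\leq\Id$. By \eqref{virial} with $a=\nabla\phi_R$,
\[
V''\leq4Q(u)+CR^{-2}+C\int_{|x|\geq R}|P|.
\]
Dominated convergence gives $V(0)=o(R^2)$ and $V'(0)=o(R)$ as $R\to\infty$. Integrating twice and using \eqref{ext}, we find
\[
0\leq V(T)\leq4\int_0^T(T-t)Q(u(t))\,dt+C\vare T^2+o(T^2).
\]
Since $C$ does not depend on $\vare$, the theorem follows.\qed

\subsection{Proof of Theorem \ref{thm blowup} and Corollary \ref{cor}}
We recall the variational argument which keeps $Q$ away from zero, cf.\ \cite[Lem.~4.1]{FLZ}. It is valid on $\R^\nu\times\T$ and on $\R^\nu$ whenever $\frac4\nu<p\leq q$. Put
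\[
I(f):=E(f)-\frac2{p\nu}Q(f)=\frac12\|\pt_yf\|_2^2+\Big(\frac12-\frac2{p\nu}\Big)\|\nabla_xf\|_2^2+\frac{q-p}{p(q+2)}\|f\|_{q+2}^{q+2},
\]
where the first term is absent on $\R^\nu$. Suppose that $Q(f)<0$, and let $f^s=s^{\nu/2}f(sx,y)$. Since $Q(f^s)>0$ for small $s$, there is $s\in(0,1)$ with $Q(f^s)=0$. Then $m_{M(f)}\leq E(f^s)=I(f^s)\leq I(f)$, that is,
\[
Q(f)\leq\frac{p\nu}2\big(E(f)-m_{M(f)}\big).
\]
If $Q(u_0)<0$ and $E(u_0)<m_{M(u_0)}$, then continuity and the conservation laws give
\begin{equation}\label{trap}
\sup_{t\in I_{\max}}Q(u(t))<0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm blowup}]
By definition $\gamma_\omega\leq m_c+\frac\omega2c$, so the second hypothesis implies the first. Hence \eqref{trap} holds, and Theorem \ref{thm virial} shows that $T_{\max}<\infty$. Applying this to $\overline{u(-t)}$ gives $T_{\min}<\infty$. Finally, $I\geq0$ shows that $m_c\geq0$, and that $E(u_0)<0$ implies $Q(u_0)<0$.
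\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The sharp Gagliardo--Nirenberg inequality \cite{Weinstein} gives
\[
m_c=(M(U)/c)^{\frac{1-s}s}E(U)>0.
\]
So \eqref{trap} holds, where we take $p=q$ in the argument above.

If $s>\frac12$, we apply Theorem \ref{thm virial} on $\R^{d+1}$ with $d=\nu-1$. If $s<\frac12$, then $\frac4\nu<q<\frac4{\nu-1}$. We regard $u$ as a $y$-independent solution on $\R^\nu\times\T$, which multiplies $Q$ by $2\pi$, and apply Theorem \ref{thm virial} with $d=\nu$. Negative times are again treated by time reversal. If $s=\frac12$, then $\nu\geq2$ and the statement is \cite[Thm.~1.1 and Lem.~3.1]{LY}.

The last assertion follows because $I(u_0)>0$ for $u_0\neq0$, so that $E(u_0)\leq0$ implies $Q(u_0)<0$.
\end{proof}

\end{document}
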